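\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\par\smallskip}

\title{The complex Plateau problem and algebraic approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every compact maximally complex submanifold of $\CC^n$ of dimension $2p-1\ge3$ bounds a holomorphic chain. Under convexity hypotheses, such chains are limits of pieces of algebraic varieties. We show that this fails in general. For every $p\ge9$ we construct a compact $p$-dimensional complex submanifold with boundary of $\CC^{2p+1}$ which is not a limit of pieces of algebraic varieties, or even of Stein subvarieties, of dimension $p$. Consequently, algebraic boundaries are not dense among the boundaries of holomorphic chains. Finally, we construct a compact submanifold of projective space with smooth pseudoconvex boundary, no small deformation of which is a domain in a compact K\"ahler manifold.
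\end{abstract}

\maketitle

\section{Introduction.}

Given a compact oriented real submanifold $M$ of a complex manifold, the complex Plateau problem asks for a holomorphic chain with boundary $M$. When $\dim M=2p-1\ge3$, it is necessary that $M$ be \emph{maximally complex}: its complex tangent spaces must have dimension $p-1$.

In affine space this condition is also sufficient, by the theorem of Harvey and Lawson \cite{HL}. In projective space it is not, and Dolbeault and Henkin \cite{DH} gave a criterion in terms of slices. Sarkis \cite{Sa} extended their criterion to products with a disk-convex K\"ahler manifold. He deduced that a compact strictly pseudoconvex CR three-manifold in a disk-convex K\"ahler manifold bounds, and embeds in affine space, as soon as it carries a nonconstant CR function.

The simplest solutions of the problem are pieces of algebraic varieties, and under convexity hypotheses they account for all solutions in the limit. By Stout \cite{St} and Demailly, Lempert and Shiffman \cite{DLS}, every relatively compact piece of a Stein submanifold of $\CC^n$ is a limit of pieces of algebraic varieties of the same dimension. Lempert \cite{Le} extended algebraic approximation to singular varieties, and proved that a fillable strictly pseudoconvex CR manifold is a hypersurface in a projective manifold. Bilski \cite{Bi} approximated by algebraic sets every analytic set which projects properly onto a Runge domain of the same dimension. In particular, there is never a local obstruction.

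The theorem of Harvey and Lawson requires no convexity, so one may ask whether these approximation theorems require it. For curves the question is settled by Runge's theorem. The aim of this article is to show that in high dimension convexity cannot be dropped. For every $p\ge9$ we obtain the following results.
\begin{enumerate}
\item There is a compact $p$-dimensional complex submanifold with boundary $D\subset\CC^{2p+1}$ such that no complex submanifold close to $D$ lies in an algebraic variety of dimension $p$. None even lies in a closed $p$-dimensional analytic subset of a pseudoconvex domain (Theorem \ref{main}).
\item The boundary of $D$ is connected and real analytic, and no maximally complex manifold close to it lies in such a variety. Thus algebraic boundaries are not dense among all boundaries (Corollary \ref{bord}).
\item No maximally complex manifold close to $\partial D$ is real algebraic. Thus Nash's approximation theorem has no analogue for maximally complex submanifolds (Corollary \ref{bord}).
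\end{enumerate}
The same construction shows that Lempert's theorem fails, even up to deformation, for weakly pseudoconvex manifolds:
\begin{enumerate}
\item[(4)] For every $p\ge6$ there is a compact $p$-dimensional submanifold of projective space, with smooth pseudoconvex boundary, such that no nearby complex structure on it makes it a domain in a compact K\"ahler manifold (Theorem \ref{psc}).
\end{enumerate}
We do not know what happens in lower dimensions, and in particular for surfaces. Nor do we address the question from \cite{DH,Sa} of whether every strictly pseudoconvex three-manifold in projective space bounds.

The obstruction is a functional equation. Hartogs extension from $D$ leads to a family of compact fourfolds $A_x$, parametrized by a disc, in which $A_x$ is glued to $A_{\lambda x}$ for an irrational rotation $\lambda$. Each $A_x$ determines a point $q(x)$ of a rigid threefold, and the gluing forces $q(\lambda x)=\alpha(q(x))$ for an automorphism $\alpha$ of this threefold. This equation survives every perturbation, and all its solutions near $q$ are transcendental.

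Several ideas are borrowed. Recording an automorphism of a torus by blow-ups, so that deformations must respect it, comes from Voisin's counterexamples to the Kodaira problem for compact manifolds \cite{Vo}; see also the recent singular example \cite{Fuj3}. Irrational rotations in algebraic automorphisms go back to McMullen \cite{Mc}, and automorphisms of the threefold used here were studied by Oguiso and Truong \cite{OT}. Neighbourhoods of normal crossing cycles are familiar from cusp singularities and from \cite{Ko}. Grauert \cite{Gr2} used flat bundles and cones to construct holomorphically separable manifolds without a Stein envelope. These works do not concern the approximation of submanifolds of $\CC^n$.

\section{Notation and preliminary results.}

Unless stated otherwise, maps and complex structures converge in the $C^\infty$ topology on compact sets. We often write line bundles additively, and $\PP(F)$ is the bundle of lines in $F$. A vector bundle on a compact manifold is \emph{negligible} if its $H^0$ and $H^1$ vanish. By Kodaira's vanishing theorem, the dual of an ample line bundle is negligible in dimension at least two.

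\subsection{Holomorphic chains and approximation.}

\begin{defi}
A \emph{Stein subvariety} of $\CC^n$ is a closed analytic subset of a pseudoconvex open set. A compact $p$-dimensional complex submanifold with boundary $D\subset\CC^n$ is \emph{approximable} if its inclusion is a $C^1$ limit of embeddings whose images are complex submanifolds contained in $p$-dimensional Stein subvarieties.
\end{defi}

\begin{prop}[\cite{HL}]\label{HL}
Let $M$ be a compact, connected, oriented, maximally complex $C^1$ submanifold of dimension $2p-1\ge3$ of a Stein manifold $\Omega$. There is a unique holomorphic $p$-chain of $\Omega\setminus M$ with finite mass, relatively compact support and boundary $[M]$. It equals $\pm[\Gamma]$ for an irreducible analytic set $\Gamma$, which lies in the holomorphic hull of $M$.
\end{prop}

\begin{prop}\label{cont}
Let $D\subset\CC^n$ be a compact connected complex submanifold of dimension $p\ge2$ with connected boundary $M$. Suppose that $M$ is a $C^1$ limit of maximally complex manifolds $M_j$ contained in $p$-dimensional Stein subvarieties $Z_j$. Then every compact smoothly bounded domain in the interior of $D$ is approximable.
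\end{prop}

\begin{proof}
Apply Proposition \ref{HL} in a pseudoconvex open set in which $Z_j$ is closed. We obtain $\Gamma_j\subset Z_j$ with $d[\Gamma_j]=\pm[M_j]$, and the $\Gamma_j$ lie in a fixed ball. By Stokes' formula, $\pm\operatorname{vol}\Gamma_j$ is the integral of a fixed form over $M_j$, so it tends to $\operatorname{vol}D$. Hence the sign is $+$ for large $j$ and the masses are bounded.

Any limit of the $[\Gamma_j]$ is a normal current with boundary $[M]$, and so has no mass on $M$. By Bishop's compactness theorem (see \cite{Ch}) it is a holomorphic chain off $M$. By uniqueness, $[\Gamma_j]\to[D]$.

Near an interior point, $D$ is a graph in some polydisc. Lelong's lower bound for volume shows that, for large $j$, $\Gamma_j$ is proper over the base of this polydisc. Its degree is one, because $[\Gamma_j]\to[D]$. So $\Gamma_j$ is a graph there, and these graphs converge to $D$.
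\end{proof}

\subsection{Stability of compact submanifolds.}

We need Kodaira's stability theorem \cite{K2} for complex structures which are close to each other but need not lie in a holomorphic family.

\begin{prop}\label{stab}
Let $Y$ be a compact submanifold of a complex manifold $(X,J)$, whose normal bundle $N$ satisfies $H^1(Y,N)=0$. There are a neighbourhood $\mathcal U$ of $Y$ in the space of smooth submanifolds and a ball $S\subset H^0(Y,N)$ with the following property. For every complex structure $J'$ close to $J$, the $J'$-complex submanifolds in $\mathcal U$ form a smooth family $(Y_s)_{s\in S}$, which converges to the family of $J$ as $J'\to J$. For a suitable complex structure on $S$, this family is holomorphic and is an open subset of the Douady space of $(X,J')$.
\end{prop}

In particular, if $N$ is negligible, there is exactly one $J'$-complex submanifold near $Y$.

\begin{proof}
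Identify a neighbourhood of $Y$ with a neighbourhood of the zero section of $N$, by a diffeomorphism whose differential along $Y$ is complex linear. For a small section $u$, pull back $J'$ by the fibrewise translation by $u$. Let $\kappa:TY\to N$ be the off-diagonal block of the result along $Y$. The graph of $u$ is $J'$-complex if and only if $\kappa=0$.

Since $J'^2=-1$, we have $\kappa a+d\kappa=0$, where the diagonal blocks $a,d$ are close to $J$. So $\kappa$ is a linear function of its $J$-antilinear part $F(J',u)$, which is a $(0,1)$-form with values in $N$. The derivative of $F$ in $u$ at $(J,0)$ is a nonzero multiple of $\dbar$.

Consider the normal component of the Nijenhuis tensor, evaluated on two vectors tangent to $Y$. In coordinates, each of its terms contains as a factor either $\kappa$ or a derivative of $\kappa$ along $Y$. Integrability therefore gives an equation $\mathcal PF=0$, where $\mathcal P$ is a linear first order operator on $Y$. Its coefficients depend continuously on the $1$-jet of $J'$ and the $2$-jet of $u$. At $(J,0)$ it is the linearized integrability condition, so we may normalize it to equal $\dbar$ there.

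By the implicit function theorem in H\"older spaces, the equation $\dbar^*F(J',u)=0$ has a unique small solution with a given small orthogonal projection $s\in H^0(Y,N)$. By the Schauder estimates it is smooth, depends smoothly on $s$, and converges with all derivatives as $J'\to J$. Since $H^1(Y,N)=0$, for this solution we have
\[
\|F\|_{W^{1,2}}\le C\bigl(\|\dbar F\|_{L^2}+\|\dbar^*F\|_{L^2}\bigr)=C\|(\dbar-\mathcal P)F\|_{L^2}\le\tfrac12\|F\|_{W^{1,2}}.
\]
So $F=0$, and we have found all the $J'$-complex submanifolds near $Y$. By semicontinuity, their normal bundles have vanishing $H^1$. The last assertion is then Kodaira's completeness theorem \cite{K1}, applied to $(X,J')$.
\end{proof}

\subsection{Filling of perturbed shells.}

Use coordinates $(z,w)$ on $\CC^{p-c}\times\CC^c$. For $0\le r\le1$ let $P_r$ be the polydisc of radius $4-r$. For $I\subset\{1,\dots,c\}$ put
\[
P^I_r=\{(z,w)\in P_r:\ |w_i|>1+r\text{ for all }i\in I\}.
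\]
The next lemma says that the shell $\bigcup_iP_r^i$ is rigid. For spherical shells without the parameters $z$, this is a case of Hamilton's theorem \cite{Ha}.

\begin{lemm}\label{shell}
Let $c\ge3$, and let $g_i:P_0^i\to U'$, $1\le i\le c$, be open holomorphic embeddings into a complex manifold. Suppose that $\gamma_{ik}=g_i^{-1}\circ g_k$ is defined on $P^{ik}_{1/2}$ and satisfies $|\gamma_{ik}-\id|\le\epsilon$ there. If $\epsilon$ is small enough, there are holomorphic maps $\psi_i:P^i_1\to P^i_0$ with $|\psi_i-\id|\le C\epsilon$ and $g_i\circ\psi_i=g_k\circ\psi_k$ on $P_1^{ik}$. The constants depend only on $p$.
\end{lemm}

\begin{proof}
We first solve the linear problem. A bounded holomorphic function $h$ on $P^I_r$ is a sum $\sum_{S\subset I}h^S$, where $h^S$ collects the Laurent monomials whose negative exponents are exactly those of the $w_i$ with $i\in S$. Each $h^S$ extends to $P^S_r$, and Cauchy's formula bounds it there by $C\sup|h|$.

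For $|S|\le2$ choose an index $l(S)\notin S$, which is possible because $c\ge3$. Given bounded holomorphic functions $a_{ik}$ on $P_r^{ik}$, put $b_i=\sum_{S\subset\{i\}}a_{i\,l(S)}^S$. For $S\subset\{i,k\}$ and $l=l(S)$, we have $a_{il}^S=0$ unless $S\subset\{i\}$, and similarly for $k$. Hence
\[
(a_{ik}-b_i+b_k)^S=(a_{ik}+a_{kl}-a_{il})^S .
\]
In supremum norms this gives
\begin{equation}\label{lin}
\|b\|\le C\|a\|,\qquad \|a_{ik}-b_i+b_k\|\le C\max_{l}\|a_{ik}+a_{kl}-a_{il}\|.
\end{equation}

Now let $a_{ik}=\gamma_{ik}-\id$ have norm $e$ at level $r$, and let $\eta>0$ satisfy $Ce\le\eta$ for a large constant $C$. The relation $\gamma_{ik}\circ\gamma_{kl}=\gamma_{il}$ and the Cauchy estimates give $\|a_{ik}+a_{kl}-a_{il}\|\le Ce^2/\eta$ at level $r+\eta/2$. Take the $b_i$ of \eqref{lin} at that level, and replace $g_i$ by $g_i\circ(\id+b_i)$. At level $r+\eta$ the new transition maps are
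\[
(\id+b_i)^{-1}\circ\gamma_{ik}\circ(\id+b_k)=\id+(a_{ik}-b_i+b_k)+O(e^2/\eta)=\id+O(e^2/\eta).
\]
Iterate from $r=1/2$ with $\eta_\nu=2^{-\nu-2}$. The norms satisfy $e_{\nu+1}\le C2^\nu e_\nu^2$, so for small $\epsilon$ the process continues and $\sum e_\nu/\eta_\nu\le C\epsilon$. The compositions of the successive maps $\id+b_i$ then converge on $P^i_1$ to the required $\psi_i$.
\end{proof}

\begin{prop}\label{fill}
Let $V$ be the total space, of dimension $p$, of a holomorphic vector bundle of rank $c\ge3$ over a manifold $W$. Let $f:V\to\CC^n$ be holomorphic, and an injective immersion on $U=V\setminus W$. Suppose that $f(D)$ is approximable for all $D$ in an exhaustion of $U$ by compact smoothly bounded domains. Then every compact set $K\subset W$ has a neighbourhood in $V$ on which there are
\begin{itemize}
\item complex structures $J_j$ converging to the given one, and
\item $J_j$-holomorphic maps $f_j\to f$, with values in $p$-dimensional Stein subvarieties $Z_j$.
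\end{itemize}
\end{prop}

\begin{proof}
A diagonal argument gives complex manifolds $U_j\subset Z_j$ which converge to $f(U)$ along every compact subset of $U$.

Cover $K$ by finitely many charts $P_a\simeq P_1$ in which $W=\{w=0\}$ and which extend beyond $\overline{P_0}$. Each $\overline{P^i_0}$ has a Stein neighbourhood in $U$. The normal sequence splits over it, so its image under $f$ has a holomorphic tubular neighbourhood. In this neighbourhood $U_j$ is a holomorphic graph for large $j$. This gives embeddings $P^i_0\to U_j$ converging to $f$.

By Lemma \ref{shell} we can correct these embeddings so that they glue to a map $g_a^j:\bigcup_iP^i_1\to U_j$, and $g_a^j\to f$. By Hartogs' theorem $g_a^j$ extends to $P_a$, with values in $Z_j$ since $Z_j$ is Stein. By the maximum principle, $g_a^j\to f$ on $P_a$. The set $P_a\setminus W$ is connected. So, by the identity theorem, $g^j_a$ maps any given compact subset of it into $U_j$ for large $j$.

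The maps $\gamma_{ab}=(g_a^j)^{-1}\circ g^j_b$ are therefore defined for large $j$ on any compact subset of $(P_a\cap P_b)\setminus W$, and they converge to the identity. By Hartogs' theorem and the maximum principle, they extend and converge on compact subsets of $P_a\cap P_b$. The relations $g_a^j\circ\gamma_{ab}=g^j_b$ and $\gamma_{ab}\circ\gamma_{bd}=\gamma_{ad}$ persist.

Embed $V$ smoothly in a Euclidean space, and let $\varrho$ be a smooth retraction of a neighbourhood onto $V$. Choose functions $\chi_b\ge0$ with compact support in $P_b$ and with sum $1$ near $K$. Near $K$, on slightly smaller charts, put
\[
\theta_a(y)=\varrho\left(\frac{\sum_b\chi_b(\gamma_{ba}y)\,\gamma_{ba}y}{\sum_b\chi_b(\gamma_{ba}y)}\right).
\]
Then $\theta_a\to\id$ and $\theta_a\circ\gamma_{ab}=\theta_b$. Hence $J_j=(\theta_a)_*J$ and $f_j=g_a^j\circ\theta_a^{-1}$ do not depend on $a$, and they have the required properties.
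\end{proof}

\subsection{A transcendental disc in a rigid threefold.}\label{disc}

Let $\omega=e^{2\pi i/3}$ and $T=\CC^3/\ZZ[\omega]^3$. Blow up the $27$ fixed points of multiplication by $\omega$, and let $Q$ be the quotient by $\langle\omega\rangle$. This is Beauville's rigid Calabi--Yau threefold \cite{Be}. It is smooth and projective, with trivial canonical bundle and $h^{0,1}=h^{2,0}=h^{2,1}=0$. Thus
\[
H^1(Q,\cO)=0,\qquad\text{and } T_Q\simeq\Omega^2_Q\text{ is negligible.}
\]
The group $GL_3(\ZZ[\omega])$ acts on $Q$.

Consider the polynomial $X^3-aX^2+\bar aX-1$ with $a\in\ZZ[\omega]$. Its vanishing at a given sixth root of unity confines $a$ to a real line. Choose $a$ off these six lines, with $|a|>3$. The roots are permuted by $X\mapsto1/\bar X$ and their sum is $a$, so exactly one root $\lambda$ has modulus one. If $\lambda$ were a root of unity, its minimal polynomial over $\mathbb Q(\omega)$ would have only unimodular roots. It would then be linear, and $\lambda$ would be a sixth root of unity, which we have excluded.

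Let $\alpha$ be a power of the companion matrix which fixes a nonzero $2$-torsion point of $T$. This point is not fixed by $\omega$. So near its image $q_0\in Q$ we have coordinates, affine on $T$, in which
\[
\alpha=\operatorname{diag}(\lambda,\mu_1,\mu_2),\qquad|\lambda|=1,\quad|\mu_1|,|\mu_2|\ne1 .
\]
Here we have renamed the eigenvalues, and $\lambda$ is still not a root of unity. For $x$ in a small disc $\Delta$ centred at $0$, put $q(x)=(x,0,0)$. Then $q(\lambda x)=\alpha(q(x))$.

\begin{lemm}\label{trans}
Let $X$ be a compact K\"ahler manifold. Let $S$ be a connected smooth open subset of the Douady space of $X\times Q$, parametrizing connected smooth threefolds $Y_\tau$ which project onto $Q$. Let $\zeta:S\to\Delta$ be holomorphic, and suppose that the fibre of $Y_\tau$ over $q(\zeta(\tau))$ has dimension two for every $\tau$. Then $\zeta$ is constant.
\end{lemm}

\begin{proof}
The irreducible component $\bar S$ of the reduced Douady space which contains $S$ is compact, by Fujiki's theorem \cite{F2}. The pairs $(\tau,y)\in\bar S\times Q$ such that the fibre of $Y_\tau$ over $y$ has dimension at least two form an analytic set. This set has finite fibres over $S$. Hence one of its irreducible components has dimension $\dim S$ and contains the graph of $q\circ\zeta$. The projection of this component to $Q$ has rank at most one.

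If $\zeta$ is not constant, the image of this projection is therefore a compact curve containing an open subset of $q(\Delta)$. It lifts to a compact irreducible curve in $T$ which is everywhere tangent to the $\lambda$-eigenline of $\alpha$. This eigenline then meets $\ZZ[\omega]^3$ in a lattice. Multiplication by $\lambda$ permutes the shortest nonzero vectors of that lattice, so $\lambda$ is a root of unity. This is a contradiction.
\end{proof}

\section{Submanifolds without algebraic approximation.}

\subsection{Main theorem.}

\begin{theo}\label{main}
For every $p\ge9$ there is a compact connected $p$-dimensional complex submanifold $D\subset\CC^{2p+1}$, with connected real analytic boundary, which is not approximable. More precisely, its interior contains a compact smoothly bounded domain which is not approximable.
\end{theo}

The proof has five steps. We shrink $\Delta$ whenever necessary, keeping it centred at $0$.

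\step{Step 1: Gluing a family of fourfolds to itself.}

Let $\cB\to\Delta$ be the blow-up of $Q\times\Delta$ along the graph of $q$. Let $\beta:\cB\to Q$ be the projection and $\mathcal E$ the exceptional divisor. The central fibre $B$ is the blow-up of $Q$ at $q_0$. The automorphism $\alpha$ lifts to an automorphism of $\cB$ which covers $x\mapsto\lambda x$.

Let $\Theta$ be a relatively ample line bundle on $\cB$. Choose $k\ge2$ so large that
\[
F_+=k\Theta-\alpha^*\Theta,\qquad F_-=k\Theta-\alpha_*\Theta
\]
are ample on $B$. Replacing $\Theta$ by a multiple, we may assume that $\Theta$ and $F_\pm$ are relatively very ample and that $F_\pm-K_B$ are ample on $B$. We have
\begin{equation}\label{id}
(k^2-1)\Theta-kF_+=\alpha^*F_-,\qquad(k^2-1)\Theta-kF_-=\alpha_*F_+.
\end{equation}
Choose sections $c_\pm$ of $F_\pm$ whose divisors $C_\pm$ are smooth over $\Delta$ and transverse to $\mathcal E$ in each fibre.

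Let $t$ be the coordinate on $\PP^1$. Let $\cA$ be the blow-up of $\cB\times\PP^1$ along $C_+\times\{0\}$ and $C_-\times\{\infty\}$. We use the following notation:
\begin{itemize}
\item $\pi:\cA\to\cB$ is the projection, and $R_\pm$ are the exceptional divisors;
\item $\cB^+$ and $\cB^-$ are the strict transforms of $\cB\times\{0\}$ and $\cB\times\{\infty\}$;
\item $\cG=\pi^{-1}(\mathcal E)$, and $\cA^*=\cB\times\CC^*\subset\cA$;
\item $A$, $B^\pm$ and $G$ are the fibres of $\cA$, $\cB^\pm$ and $\cG$ over $x=0$. They are smooth.
\end{itemize}
For an integer $l\ge2k+3$, to be fixed below, define a line bundle $N$ on $\cA$ by
\[
-N=(k^2-1)\pi^*\Theta-k(R_++R_-)+\cO_{\PP^1}(l).
\]

The fibre coordinate $u=t/c_+$ identifies a neighbourhood $\cA^+$ of $\cB^+$ with the total space of $-F_+$ over $\cB$. On $\cA^+$ we have $R_+=\pi^*C_+$. By \eqref{id}, the total space of $N|_{\cA^+}$ is therefore the vector bundle $(-F_+)\oplus(-\alpha^*F_-)$ over $\cB$. In the same way, over a neighbourhood $\cA^-$ of $\cB^-$ it is $(-F_-)\oplus(-\alpha_*F_+)$. The map
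\[
\Phi(y,u,v)=(\alpha y,v,u)
\]
is an isomorphism between these two bundles.

Choose Hermitian metrics on their summands which are preserved by $\Phi$, and a metric on $N$ which agrees with them near $\cB^\pm$. Let $\widehat W$ be the open disc bundle of small radius $r$ in $N$. Identify the two disjoint open sets $\{|u|<r,\ |v|<r\}$ of $\widehat W$ by $\Phi$. This plumbing gives a Hausdorff complex manifold $W_1$ of dimension $6$, and a local biholomorphism $\widehat W\to W_1$.

The image $\Sigma$ of the zero section $\cA$ is a normal crossing divisor with normalization $\cA$. Its equation in the glued region is $uv=0$. The image $\Sigma_0$ of $A$ is compact. The function $|x|^2$ descends to a plurisubharmonic function on $W_1$.

\step{Step 2: Pseudoconvexity and holomorphic functions.}

Put $L=\cO(-\Sigma)$. Since $\cB^\pm\sim\cO_{\PP^1}(1)-R_\pm$, we have
\[
L|_{\cA}=-N-\cB^+-\cB^-=(k^2-1)\pi^*\Theta-(k-1)(R_++R_-)+\cO_{\PP^1}(l-2).
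\]
Also $K_A+B^++B^-=\pi^*K_B$. Hence $K_{W_1}|_A=K_A-N=\pi^*K_B+L|_A$.

\begin{lemm}\label{ample}
For large $l$, the bundles $-N$, $L$ and $2L-K_{W_1}$ are ample on $A$.
\end{lemm}

\begin{proof}
Up to a twist by $\cO_{\PP^1}(l-2)$ or $\cO_{\PP^1}(l)$, each has the form $\pi^*F-e(R_++R_-)$ with $e\ge1$. By \eqref{id}, the bundles $F-eF_\pm$ are ample on $B$ in all three cases. It suffices to show that such a bundle is relatively ample over $\PP^1$.

Over $t\ne\infty$ it equals $\pi^*(F-eF_+)+e(\pi^*F_+-R_+)$. The bundle $\pi^*F_+-R_+$ is generated by $c_+$ and $tH^0(B,F_+)$. Together with $\pi$, the resulting morphism embeds each fibre in a product of $B$ with a projective space. So the sum is ample on each fibre. The same argument applies over $t\ne0$.
\end{proof}

Fix such an $l$. Ampleness descends from $A$ to $\Sigma_0$. A line bundle which is ample on a compact analytic set has a positively curved metric near that set (see \cite{Gr1}). So $L$ and $2L-K_{W_1}$ are positive near $\Sigma_0$.

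Let $\varsigma$ be the canonical section of $-L=\cO(\Sigma)$, and put
\[
\rho=|\varsigma|^2+|x|^2 .
\]
Near $\Sigma_0$ this function is plurisubharmonic, strictly so off $\Sigma$, and its zero set is $\Sigma_0$. For small $\epsilon$, the component $W$ of $\{\rho<\epsilon\}$ containing $\Sigma_0$ is relatively compact and weakly $1$-complete. From now on we restrict everything to $W$, so that $\Delta=\{|x|^2<\epsilon\}$.

We use two classical facts about a positive line bundle $P$ on a weakly $1$-complete manifold. First, $H^1(K+P)=0$ \cite{Na}. Second, on any relatively compact open set, finitely many sections of a high power of $P$ define an embedding in projective space \cite{F1}.

By the second fact, after decreasing $\epsilon$, there are sections $h_\nu$ of a bundle $H=dL$, with $d\ge2$, which embed $W$ in a projective space.

By the first fact, $H^1(W,2L)=0$, so every section of $L|_\Sigma$ extends to $W$. Let $\vartheta$ run through finitely many sections of $(k^2-1)\Theta$ which embed $\cB$ in a projective space. Regard $\vartheta t^k$ and $\vartheta t^{k+1}$ as sections of $(k^2-1)\pi^*\Theta+\cO_{\PP^1}(l-2)$. They vanish to order at least $k$ along $\cB^\pm$ and $R_\pm$. So they are sections of $L|_\cA$ which vanish on $\cB^\pm$, and they descend to $\Sigma$. Their extensions are holomorphic functions $g_\mu$ on $W$ which vanish on $\Sigma$. The differentials $dg_\mu$, regarded as sections of $-N$, embed $\cA^*$ in a projective space.

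For $c\ge0$ let $V$ be the total space of $(-H)^{\oplus c}$ over $W$. It has dimension $p=6+c$, and we write $w=(w_1,\dots,w_c)$ for a point of the fibre. Let $\widehat V$ be its pull-back to $\widehat W$. Then $\Phi$ lifts to $\widehat V$, and $\cA\subset\widehat V$ has normal bundle $N\oplus(-H)^{\oplus c}$. Put
\[
E=\PP\bigl(N\oplus(-H)^{\oplus c}\bigr),
\]
a manifold of dimension $p-1$ fibred over $\cA$. The map $f=(g_\mu,\ h_\nu w_i)$ from $V$ to an affine space has the following properties.
\begin{enumerate}
\item[(a)] It is an injective immersion on $U=V\setminus W$.
\item[(b)] It vanishes on $\Sigma$. Over $\cA^*$ its differential is injective on the normal bundle of $\cA$, and induces an injective immersion of $E|_{\cA^*}$ in projective space.
\end{enumerate}
Indeed, $(h_\nu w_i)$ maps $U$ onto the punctured cone over the Segre embedding of $W\times\PP^{c-1}$. The map in (b) is $[n:w]\mapsto[dg_\mu(n):h_\nu w_i]$, and each of its two groups of coordinates, where nonzero, determines the base point to first order. A generic linear projection preserves (a) and (b). So we may assume that $f$ takes values in $\CC^{2p+1}$.

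\step{Step 3: Rigidity of the functional equation.}

In Steps 3 and 4, $J_j$ is any sequence of complex structures on a neighbourhood of $\Sigma_0$ in $V$ converging to the given one. We pull these structures back to $\widehat V$. The map $\Phi$ is holomorphic for all of them.

\begin{prop}\label{rigid}
There is a disc $\Delta'\subset\Delta$ centred at $0$ such that, for large $j$, there exist
\begin{itemize}
\item a $J_j$-complex submanifold $\cA^j\subset\widehat V$ and a smooth hypersurface $\cG^j\subset\cA^j$,
\item a proper holomorphic submersion $\zeta:\cA^j\to\Delta'$ and a holomorphic map $\beta^j:\cA^j\to Q$,
\end{itemize}
which converge over $\Delta'$ to $\cA$, $\cG$, $x$ and $\beta\circ\pi$ respectively, and satisfy:
\begin{enumerate}
\item $\beta^j=q\circ\zeta$ on $\cG^j$;
\item every $J_j$-holomorphic function on the given neighbourhood of $\Sigma_0$ is constant on $\cA^j$.
\end{enumerate}
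\end{prop}

\begin{proof}
The maps $A\to Q$, $B\to Q$ and $G\to\mathcal E\cap B=\PP^2$ are compositions of blow-ups with smooth centres and projections with fibre $\PP^1$. Pull-back by them preserves the cohomology of vector bundles. In particular $H^1(\cO)=0$ on $A$, $B$ and $G$.

Each normal bundle in the following table is a successive extension of one copy of $\cO$, coming from the parameter $x$, and of the negligible bundles listed.
\[
\begin{array}{l|l}
A\subset\widehat V& N,\ -H\\
B^\pm\subset\cA& -F_\pm\\
B^\pm\subset\widehat V& -F_\pm,\ N,\ -H\\
G\subset\cA& \pi^*\cO_{\PP^2}(-1)\\
\text{graph of }\beta\circ\pi|_A\ \subset\cA\times Q& (\beta\circ\pi)^*T_Q
\end{array}
\]
So in each case $h^1=0$ and $h^0=1$, and Proposition \ref{stab} applies. For the original structure, the resulting families are the obvious ones parametrized by $x$. Below, $j$ is large and the parameter $s$ lies in a disc which is small but independent of $j$.

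The first line gives a holomorphic family $(A_s)$ of $J_j$-complex submanifolds. Since it converges to the fibration $\cA\to\Delta$, its union is a complex submanifold $\cA^j$, fibred over the parameter disc and converging to $\cA$.

Now apply Proposition \ref{stab} in $\cA^j$ and in $\cA^j\times Q$. A compact connected complex submanifold of $\cA^j$ lies in a fibre. Comparing with the limit families, we obtain in each fibre $A_s$ submanifolds $B^\pm_s$ and $G_s$ and a map $\beta_s:A_s\to Q$, all depending holomorphically on $s$. Let $\cG^j=\bigcup G_s$, and let $\beta^j$ be the map equal to $\beta_s$ on $A_s$. The set $\beta_s(G_s)$ lies in a coordinate chart at $q_0$, so it is a single point $m(s)$. The map $m$ is holomorphic and converges to $q$.

By the third line of the table, the $J_j$-complex submanifolds of $\widehat V$ near $B^\pm$ form a one-parameter family, which must be $(B_s^\pm)$. Since $\Phi(B^+)=B^-$, we get
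\[
\Phi(B^+_s)=B^-_{\sigma(s)}
\]
for a holomorphic map $\sigma$ which converges to the rotation by $\lambda$.

The maps $\beta_{\sigma(s)}\circ\Phi$ and $\alpha\circ\beta_s$ from $B_s^+$ to $Q$ are both close to $\alpha\circ\beta$. They coincide, by the uniqueness in Proposition \ref{stab}, because the graph of $\alpha\circ\beta$ in $B\times Q$ has negligible normal bundle. Likewise $\Phi(G_s\cap B_s^+)$ and $G_{\sigma(s)}\cap B^-_{\sigma(s)}$ coincide, because both are close to the exceptional plane of $B$, whose normal bundle $\cO_{\PP^2}(-1)$ is negligible. Therefore
\[
m(\sigma(s))=\alpha(m(s)).
\]

Write $m=(\zeta,m_1,m_2)$ in the coordinates of Section \ref{disc}. Since $m\to q$, the function $\zeta$ is a coordinate on the parameter disc, and its range contains a fixed disc $\Delta'$. In this coordinate the equation reads
\[
\sigma(\zeta)=\lambda\zeta,\qquad m_i(\lambda\zeta)=\mu_im_i(\zeta)\quad(i=1,2).
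\]
As $|\mu_i|\ne1$, we get $m_1=m_2=0$. This proves (1).

A holomorphic function as in (2) is constant on each fibre of $\cA^j$. It takes the same value on the fibres over $\zeta$ and $\lambda\zeta$, because their images in $V$ meet. Since $\lambda$ is not a root of unity, it is constant.
\end{proof}

\step{Step 4: Absence of K\"ahler compactifications.}

Let $E^j$ be the projectivized normal bundle of $\cA^j$ in $(\widehat V,J_j)$. We identify it with $E|_{\Delta'}$ by diffeomorphisms, in such a way that the complex structures converge. Put $B^1=B\times\{1\}\subset\cA^*$. We also regard $B^1$ as a submanifold of $E$, through the section $\PP(N)$.

\begin{prop}\label{nocomp}
Let $O$ be a sufficiently small fixed neighbourhood of $B^1$, either in $V$ or in $E$. For large $j$, the manifold $O$ with its $j$-th complex structure is not biholomorphic to an open subset of a compact K\"ahler manifold.
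\end{prop}

\begin{proof}
The normal bundle of $B^1$ in $\cA$ is trivial of rank two. Its normal bundle in $O$ is a successive extension of this trivial bundle and of negligible line bundles. These are $N$ and $-H$ in the first case, and $-N-H=(1-d)L$ in the second. By Proposition \ref{stab}, the submanifolds near $B^1$ for the $j$-th structure form a two-parameter family $(B_\tau)$.

In the first case, the submanifolds of $\cA^j$ near $B^1$ already form a two-parameter family, so $B_\tau\subset\cA^j$. In the second case, the projection $E^j\to\cA^j$ embeds $B_\tau$. In both cases we have embeddings $\iota_\tau:B_\tau\to\cA^j$ which are close to the inclusion of $B^1$ and depend holomorphically on $\tau$.

The function $\zeta\circ\iota_\tau$ is a constant $\zeta(\tau)$. It is not constant in $\tau$, because this is so in the limit. The manifold $\iota_\tau(B_\tau)$ meets $\cG^j$ transversally along a surface. By Proposition \ref{rigid}, $\beta^j$ maps this surface to the point $q(\zeta(\tau))$.

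Let $Y_\tau\subset O\times Q$ be the graph of $\beta^j\circ\iota_\tau$. It projects onto $Q$ with degree one. Since $\beta^*T_Q$ is negligible, Proposition \ref{stab} shows that the Douady space of $O\times Q$ is smooth of dimension two at $Y_\tau$. So the $Y_\tau$ form an open subset of it. If $O$ were open in a compact K\"ahler manifold $X$, they would form an open subset of the Douady space of $X\times Q$. This contradicts Lemma \ref{trans}.
\end{proof}

\step{Step 5: The tangent cone.}

Now let $c=p-6\ge3$. Let $W'$ be the component containing $\Sigma_0$ of $\{\rho\le\epsilon'\}$, for a regular value $\epsilon'<\epsilon$. The part of $U$ over $W'$ where $r\le|w|\le1/r$ is the product of an interval with a connected sphere bundle whose boundary is nonempty. So its boundary is connected. Rounding the corners and approximating a defining function, we obtain an exhaustion of $U$ by compact connected domains $D_i$ with connected real analytic boundaries, each in the interior of the next.

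Suppose that every $f(D_i)$ is approximable. Proposition \ref{fill}, with $K=\Sigma_0$, gives complex structures $J_j$ and $J_j$-holomorphic maps $f_j\to f$ with values in $p$-dimensional Stein subvarieties $Z_j$. By Proposition \ref{rigid}, $f_j$ is equal to a constant $v_j\in Z_j$ on $\cA^j$. Its differential therefore induces a holomorphic map from the normal bundle of $\cA^j$ to $\CC^{2p+1}$.

The values of this map are limits of secants of $Z_j$ through $v_j$. So they lie in the tangent cone of $Z_j$ at $v_j$, which is an \emph{algebraic} cone of dimension at most $p$ (see \cite{Ch}). By property (b) and the convergence $f_j\to f$, there is a fixed small connected neighbourhood $O$ of $B^1$ in $E$ on which, for large $j$, the projectivized differential is a holomorphic embedding for the $j$-th structure. Its image lies in a projective variety of dimension at most $p-1=\dim O$.

Take an irreducible component of this variety which contains the image. The embedding lifts to an injective holomorphic map from $O$ to its normalization. Since the dimensions agree, the lift is an open embedding into the regular locus. After resolving the singularities, $O$ becomes an open subset of a projective manifold. This contradicts Proposition \ref{nocomp}.

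Hence some $f(D_i)$ is not approximable, and $D=f(D_{i+1})$ satisfies Theorem \ref{main}.\qed

\subsection{The boundary problem in affine space.}

\begin{coro}\label{bord}
For every $p\ge9$ there is a compact, connected, real analytic, maximally complex submanifold $M\subset\CC^{2p+1}$ of dimension $2p-1$, which bounds a smooth complex manifold and has the following property. If a maximally complex submanifold $M'$ is sufficiently $C^1$ close to $M$, then
\begin{enumerate}
\item $M'$ lies in no Stein subvariety of dimension $p$, and in particular in no algebraic variety of dimension $p$;
\item $M'$ is not real algebraic, nor a connected component of a real algebraic set.
\end{enumerate}
\end{coro}

By Proposition \ref{HL}, all these $M'$ bound holomorphic chains. They form a nonempty open set of boundaries, none of which bounds a piece of an algebraic variety.

\begin{proof}
Take $M=\partial D$ with $D$ as in Theorem \ref{main}. Assertion (1) follows from Proposition \ref{cont}.

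Put $n=2p+1$, and suppose that $M'$ is semialgebraic. Its complexification in $\CC^n\times\overline{\CC^n}$ is an algebraic set of dimension $2p-1$, each of whose components contains an open piece of $M'$. At a generic point of such a piece, the image of the differential of the first projection is $TM'+iTM'$, which has complex dimension $p$. So the projection has generic rank $p$ on each component, and $M'$ lies in an algebraic variety of dimension $p$. This contradicts (1).
\end{proof}

\subsection{Embedding of pseudoconvex manifolds.}

The manifold $V$ itself shows that strict pseudoconvexity in Lempert's theorem cannot be weakened to pseudoconvexity. This remains so if one assumes a projective embedding and allows a small deformation.

\begin{theo}\label{psc}
For every $p\ge6$ there is a compact $p$-dimensional complex submanifold $D$ of a projective space with the following properties.
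\begin{enumerate}
\item The boundary of $D$ is smooth and pseudoconvex. It is strictly pseudoconvex outside its intersection with an analytic set of dimension $5$.
\item No complex structure on $D$ which is sufficiently close to the given one makes its interior biholomorphic to an open subset of a compact K\"ahler manifold.
\end{enumerate}
\end{theo}

\begin{proof}
Take $c=p-6$. The sections $h_\nu$ and the functions $h_\nu w_i$ embed $V$ in the product of a projective space with an affine space, and hence in a projective space. Since $H$ is positive, the function $\rho+|w|^2$ is plurisubharmonic on $V$, and strictly so off $\Sigma$. Let $D$ be the component containing $\Sigma_0$ of $\{\rho+|w|^2\le\epsilon'\}$, for a regular value $\epsilon'<\epsilon$. It is compact and satisfies (1).

If (2) failed, there would be a sequence of complex structures $J_j$ on $D$, converging to the given one, for each of which a fixed neighbourhood of $B^1$ is open in a compact K\"ahler manifold. This contradicts Proposition \ref{nocomp}.
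\end{proof}

\end{document}
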